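\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Ooguri-Vafa asymptotics for Calabi-Yau hypersurfaces\\ near the large complex structure limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cf}{\emph{cf.} }
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Sing}{\mathrm{Sing}}
\begin{document}
\maketitle

\begin{abstract}
We determine the Ricci-flat metrics on the hypersurfaces $\{Z_0\cdots Z_{n+1}+e^{-s}F(Z)=0\}\subset\mathbb{CP}^{n+1}$, as $s\to\infty$, along the SYZ discriminant outside a set of codimension three. In every dimension they are asymptotic, with all derivatives, to the product of an Ooguri-Vafa metric and a flat metric. Thus Taub-NUT$\times\C^{n-2}$ bubbles form, the curvature grows like $s^2\log s$ at unit diameter, and the special Lagrangian fibration extends up to tubes much thinner than a fibre.
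\end{abstract}

\section{Introduction}

According to Strominger, Yau and Zaslow \cite{SYZ}, a Calabi-Yau $n$-fold near a large complex structure limit should be fibred by special Lagrangian tori, with singular fibres over a discriminant. The expected description of the Ricci-flat metric \cite{GW,KS,Li3} has three layers.
\begin{itemize}
\item Away from the discriminant the metric is almost semiflat.
\item Near a general point of the discriminant, which has codimension two in the limit, it is almost the product of the Ooguri-Vafa metric \cite{OV} and a flat metric.
\item Over the deeper strata, which occur for $n\geq3$, further models appear.
\end{itemize}

For K3 surfaces this is the theorem of Gross and Wilson \cite{GW}. Their gluing construction starts from an elliptic fibration and a hyperk\"ahler rotation, neither of which is available for holonomy $SU(n)$ with $n\geq 3$.

The first layer is now well understood. Y. Li established it for the Fermat family \cite{LiFermat}, and Hultgren, Jonsson, Mazzon and McCleerey for general hypersurfaces in projective space \cite{HJMM}. The case of all polarised maximal degenerations follows from recent work of Li \cite{Li26} and Blum-Liu \cite{BL}. For hypersurfaces, the limiting real Monge-Amp\`ere (MA) metric is smooth outside codimension two \cite{AHJMM}, and for $n=2$ its singularities are those of Gross and Wilson \cite{JMPS}.

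These results leave out the region where curvature concentrates and the fibres degenerate, a problem raised in the introduction of \cite{LiFermat}. Local models for that region were proposed by Zharkov \cite{Zharkov} and constructed for $n=3$ by Li \cite{Li3}. Sun and Zhang \cite{SZ} found Taub-NUT bubbles in all dimensions by gluing, in degenerations whose limit is an interval. To our knowledge the second layer has not been verified for any large complex structure limit with holonomy $SU(n)$, $n\geq3$. We verify it here for hypersurfaces in projective space, including the quintic threefold.

Let $n\geq2$, $d=n+2$, and
\[
X_s=\{Z_0Z_1\cdots Z_{n+1}+e^{-s}F(Z)=0\}\subset\mathbb{CP}^{n+1},\qquad s\gg1 .
\]
Here $F$ has degree $d$, and its restriction to each coordinate subspace is nonzero and has smooth zero scheme. This includes the Fermat polynomial and a general $F$. Let $\omega_s$ be the Ricci-flat metric in the class $2\pi s\,c_1(\mathcal O(d))$. With this scaling the general SYZ fibre has size of order $1$, and $X_s$ has diameter of order $s$. The base is
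\[
S=\{t\in\R^{n+2}_{\geq0}:\ \textstyle\sum t_i=1,\ \min t_i=0\},
\]
and there is a logarithm map $\Pi_s:X_s\to S$ (\cf section \ref{sec:deg}). The discriminant $\Sing\subset S$ is the set where $\min t_i$ and $\max t_i$ are both attained at least twice. Let $\Sing^\circ$ be the part where each is attained exactly twice. The rest of $\Sing$ has codimension three in $S$. For the quintic, $\Sing$ is a graph with 20 vertices, and $\Sing^\circ$ consists of its 30 open edges.

Given $t\in\Sing^\circ$, order the indices so that $t_0=t_1$ are maximal and $t_2=t_3=0$. The \emph{slice} of width $\delta$ at $t$ is
\[
U_{t,s}=\Big\{Z\in X_s:\ |\Pi_s(Z)-t|<\delta,\quad \Big|\log\frac{|Z_j|}{|Z_2Z_3|^{1/2}}+st_j\Big|<1\ \text{ for } j\geq4\Big\}.
\]
As $t$ varies, the slices cover the preimage of a neighbourhood of $\Sing^\circ$. Let $P(w)=F(0,0,w,1,0,\ldots,0)$, with roots $e^{\eta_1},\ldots,e^{\eta_d}$. The Ooguri-Vafa metric with parameter $A$ lives on an open part of the surface $Y=\{xy=P(w)\}$. It is a Gibbons-Hawking metric with moment map $\mu$ and $d$ centres, at $\mu=0$, $w=e^{\eta_i}$. We write $u=\log|w|$ and $r=|(\mu,u)|$. A \emph{model} on $Y\times(\C^*)^{n-2}$ is, locally and up to a shear, the product of a multiple of this metric and a flat metric (\cf section \ref{sec:model}).

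\begin{thm}\label{main}
Let $\mathcal K\subset\Sing^\circ$ be compact and $0<\alpha<1$. There is $\delta>0$ such that the following holds for all $t\in\mathcal K$ and all large $s$. The slice $U_{t,s}$ embeds holomorphically in $Y\times(\C^*)^{n-2}$, and there is a model $\omega_{t,s}$ with
\[
|\nabla^k(\omega_s-\omega_{t,s})|_{\omega_{t,s}}\leq C_k\Big(\frac{1+r}{s}\Big)^{\alpha}(1+r)^{-k}\quad\text{on }U_{t,s},\qquad k\geq0 .
\]
Its parameter is $A=\frac{n+2}{2\pi}\log s+O(1)$. The scales of its two factors are bounded above and below, and its shear is bounded, independently of $t$ and $s$.
\end{thm}

The estimate holds through the centres, where the curvature is largest. It has two consequences.

\begin{cor}\label{bubble}
On $\bigcup_{t\in\mathcal K}U_{t,s}$, the supremum of the curvature of $s^{-2}\omega_s$ lies between $C^{-1}s^2\log s$ and $Cs^2\log s$. If $p_s\in U_{t,s}\cap\{Z_0=Z_1=0\}$, then after rescaling by a factor comparable to $\log s$, the pointed manifolds $(X_s,\omega_s,p_s)$ converge smoothly to Taub-NUT$\times\C^{n-2}$.
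\end{cor}

\begin{thm}\label{slag}
There is $\beta>0$ such that for large $s$, the special Lagrangian fibration of the generic region extends to an open set containing every point of $U_{t,s}$, $t\in\mathcal K$, with
\[
\min_i|(\mu,u-\mathrm{Re}\,\eta_i)|\geq s^{-\beta}.
\]
Its fibres are small perturbations of the tori of the model.
\end{thm}

In particular the fibration surrounds the omitted tubes, and has a Picard-Lefschetz monodromy for each centre. The thickening of the discriminant predicted by Joyce \cite{Joyce} can only take place inside these tubes.

The proof uses no gluing. Its starting point is the known $C^0$-convergence of the potentials, and it has two main steps.
\begin{itemize}
\item (\cf section \ref{sec:flat}) At every point of $\Sing^\circ$, some affine blow-up of the limiting real MA potential is quadratic. We use the monotonicity formula of Collins and Tong \cite{CT}, which we reprove in the case needed. The homogeneous limits are then classified by the equality case of the Brascamp-Lieb inequality \cite{BrL}.
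\item (\cf section \ref{sec:decay}) If a Calabi-Yau potential is $C^0$-close to a model at one scale, then it is closer to another model at a smaller scale. The key fact is that, to leading order, the first variations of the models realise all quadratic polynomials on the base. They can therefore serve both as corrections and as barriers. The barriers control the potential near the centres, where no curvature bound is known in advance.
\end{itemize}
The second step follows the scheme of Sz\'ekelyhidi \cite{Sz} and Chiu-Sz\'ekelyhidi \cite{CS}, who treat noncollapsed singularities. Here the metrics collapse at every scale of the iteration. The resulting $\epsilon$-regularity statement, Theorem \ref{epsreg}, is local and does not refer to $X_s$.

Section \ref{sec:back} collects the results that we quote, and section \ref{sec:deg} describes $X_s$ near the discriminant. Sections \ref{sec:flat}--\ref{sec:decay} contain the analysis, and section \ref{sec:final} proves the statements above.

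We do not prove the full SYZ conjecture. The following questions remain.
\begin{itemize}
\item We say nothing about the codimension three strata. For the quintic these are the 20 vertices, where the models of \cite{Li3} are expected.
\item We do not construct the special Lagrangian fibres inside the thin tubes.
\item For a general degeneration, the hypothesis of Theorem \ref{epsreg} would have to be checked without the symmetry of the limit potential used in section \ref{sec:flat}.
\end{itemize}

\section{Analytic backgrounds}\label{sec:back}

We put $dd^c=2\sqrt{-1}\partial\bar\partial$, so that $dd^c\frac12|\mathrm{Re}\,\zeta|^2$ is the Euclidean form on $\C^n$.

\subsection{Small perturbations of complex Monge-Amp\`ere solutions}

\begin{thm}[Savin \cite{Savin}]\label{savin}
Let $K$ be a smooth strictly psh function on the unit ball of $\C^n$, with $(dd^cK)^n$ equal to the Euclidean volume form. There is $\epsilon>0$, depending on $\norm{K}_{C^5}$, with the following property. Suppose $\varphi$ is smooth and psh, $(dd^c\varphi)^n=e^f(dd^cK)^n$ with $f$ pluriharmonic, and $\norm{\varphi-K}_{C^0}+\norm{f}_{C^0}\leq\epsilon$. Then
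\[
\norm{\varphi-K}_{C^k(B_{1/2})}\leq C_k(\norm{\varphi-K}_{C^0}+\norm f_{C^0}).
\]
\end{thm}

Savin's theorem bounds $\varphi$ in $C^{2,\gamma}$. The linear form of the estimate then follows from Schauder theory for the equation of $\varphi-K$.

\subsection{The limit potential}

Let $\Delta=\{m\in\R_{\geq0}^{n+2}:\sum m_i=d\}$. Write $\omega_s=s^2dd^c\varphi_s$, where $\varphi_s$ is a function on the cone over $X_s$ with $\varphi_s(aZ)=\varphi_s(Z)+\frac ds\log|a|$.

\begin{thm}\label{known}
There is a convex function $\psi(t)=\max_{m\in\partial\Delta}(-\langle m,t\rangle-\psi^*(m))$ on $\R^{n+2}$, invariant under permutations, with the following properties.
\begin{enumerate}
\item For $t\in S$ the maximum is attained at a single point $m(t)$, and $m:S\to\partial\Delta$ is a homeomorphism. The entry $m_i(t)$ is maximal exactly when $t_i=0$, and is zero exactly when $t_i$ is maximal.
\item On each facet of $S$, the function $\psi$ is strictly convex and $C^1$ up to the boundary. In the interior it is smooth with constant Hessian determinant. Its gradient maps the facet homeomorphically onto a convex polytope.
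\item After adding constants to $\varphi_s$, we have $\sup_{X_s}|\varphi_s-\psi(-s^{-1}\log|Z|)|\to0$.
\end{enumerate}
\end{thm}

The function $\psi$ is constructed in \cite{HJMM}, where it is shown to induce the non-archimedean Calabi-Yau metric. Parts (1) and (2) are \cite[Theorems A, B]{AHJMM}; see Step 1 in the proof of Theorem B there. Part (3) is then the $C^0$-hybrid convergence theorem \cite[Theorem 1.2]{Li25}.

\subsection{Perturbation of special Lagrangian fibrations}

We need the argument of Zhang \cite{Zhang} with its constants made explicit.

\begin{lem}\label{perturb}
There is $N=N(n)$ with the following property. Let $(\omega_0,\Omega_0)$ be a Calabi-Yau structure on $T^n\times B_1$ whose fibres $T^n\times\{p\}$ are special Lagrangian. Suppose its coefficients and those of the inverse metric are bounded in $C^5$ by $L\geq2$. Let $(\omega,\Omega)$ be a Calabi-Yau structure at $C^5$-distance $\epsilon\leq L^{-4N}$ from it, with $\omega$ exact.

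Then for each $p\in B_{1/2}$ there is a unique special Lagrangian graph $\{p+\nu\}$ with $\int_{T^n}\nu=0$ and $\norm\nu_{C^{2,1/2}}\leq L^{-2N}$. It satisfies $\norm{\nu}_{C^{2,1/2}}\leq L^N\epsilon$, and these graphs foliate an open set containing $T^n\times B_{1/4}$.
\end{lem}

\begin{proof}
Normalise the phases so that the periods over $T^n$ are positive. Then $\omega$ and $\mathrm{Im}\,\Omega$ restrict to exact forms on every graph. By McLean \cite{McLean}, the linearised equation for $(\omega_0,\Omega_0)$ is $(d,d^*)$ applied to the 1-form $\iota_\nu\omega_0$. Its kernel has dimension $n$, so it consists of the constant fields $\nu$.

The fibre metric is $L^C$-bilipschitz to the standard one. Hence the first nonzero eigenvalue on 1-forms is at least $L^{-C}$, by the min-max principle for exact forms. The Schauder constants are also polynomial in $L$. So on fields of mean zero the linearisation has an inverse of norm at most $L^C$, and the contraction principle applies. Differentiating the equation in $p$ gives $|\partial_p\nu|\leq L^C\epsilon$, so the graphs foliate.
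\end{proof}

\section{The hypersurfaces near the discriminant}\label{sec:deg}

For $Z\in X_s$ put $\tau_i=-s^{-1}\log(|Z_i|/\max_j|Z_j|)\in[0,\infty]$. The equation of $X_s$ gives $\sum\tau_i\geq1-O(1/s)$. If $\sum\tau_i\leq1$, let $\Pi_s(Z)=\tau/\sum\tau_i$. Otherwise let $\Pi_s(Z)_i=\min(\tau_i,a)$, with $a$ chosen so that the sum is $1$.

Fix $t^0\in\Sing^\circ$, with $t^0_0=t^0_1>t^0_j>t^0_2=t^0_3=0$ for $j\geq4$.

\subsection{Complex structure}

Set $Z_3=1$, and define coordinates by
\[
Z_2=w,\qquad Z_j=e^{-st_j^0}z_j\ (j\geq4),\qquad Z_0=e^{-st_0^0}x,\qquad Z_1=-e^{-st_0^0}\frac{y}{w\prod z_j}.
\]
Let $\mathcal N(a)=\{|x|,|y|,|w|^{\pm1},|z_j|^{\pm1}<e^{as}\}$. For some $\delta_0>0$ and all small $a$, the equation of $X_s$ on $\mathcal N(a)$ reads
\[
xy=P(w)+E,\qquad |E|\leq e^{-\delta_0s}.
\]
The roots of $P$ are simple and nonzero. Put
\[
Y_n=Y\times(\C^*)^{n-2},\qquad \Omega=d\log x\wedge d\log w\wedge\bigwedge d\log z_j .
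\]
Let $\Omega_s$ be the holomorphic volume form on $X_s$ obtained as the residue of $dx\wedge dy\wedge d\log w\wedge\bigwedge d\log z_j/(xy-P-E)$, with the sign chosen to match $\Omega$.

\begin{lem}\label{normal}
For small $a$, a neighbourhood of $X_s\cap\mathcal N(a)$ is biholomorphic to an open subset of $Y_n$. The biholomorphism moves the coordinates by $O(e^{-\delta_0s/2})$, and identifies $\Omega_s$ with $(1+O(e^{-\delta_0s/2}))\Omega$.
\end{lem}

\begin{proof}
Choose polynomials with $a_1P+a_2P'=1$. Put $\Xi=a_1x\partial_x-a_2\partial_w$ and $H_\lambda=xy-P-\lambda E$ for $0\leq\lambda\leq1$. Then $\Xi H_0=1+a_1H_0$. On $\mathcal N(2a)$, the coefficients of $\Xi$ and the losses in the Cauchy estimates are at most $e^{Cas}$.

So if $a\ll\delta_0$, then $\Xi H_\lambda$ is close to $1$ near $\{H_\lambda=0\}$. There the vector field $E\,\Xi/(\Xi H_\lambda)$ and its divergence are $O(e^{-\delta_0s/2})$. Its flow preserves the value of $H_\lambda$. Hence it carries $\{H_0=0\}$ to $\{H_1=0\}$, and changes the residue form only by its Jacobian.
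\end{proof}

We make this identification from now on. We write $u=\log|w|$ and $\chi_j=\log|z_j|-u/2$.

\subsection{The real Monge-Amp\`ere equation}

On $S$ near $t^0$ we use the coordinates $v=(v_1,v_2,v')$ given by
\[
v_1=\tfrac12(t_1-t_0),\qquad v_2=t_3-t_2,\qquad v'_j=t_j^0-t_j+\tfrac12(t_2+t_3)\quad(j\geq4).
\]
They are affine on the two facets $t_2=0$ and $t_3=0$, which become $v_2\geq0$ and $v_2\leq0$. Let $m^0=m(t^0)$. By Theorem \ref{known}, $m^0_2=m_3^0>m^0_j>m_0^0=m_1^0=0$. Define
\[
\Phi(v)=\psi(t)-\psi(t^0)+\langle m^0,t-t^0\rangle .
\]
By symmetry, $\Phi$ is even in $v_1$ and in $v_2$.

On the facet $t_2=0$ we have $d\Phi=-\sum(m_i-m_i^0)dt_i$. So the gradient $p=\nabla\Phi$ satisfies
\[
p_1=m_0-m_1,\qquad p_2=\tfrac d4(m_0+m_1)+\tfrac12(m_2-m_3).
\]
Near $m^0$, the image of this facet is given by $\min(m_0,m_1)=0$ and $m_2\geq m_3$. Thus $m_0+m_1=|p_1|$, and we obtain the following description.

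\medskip\noindent
$(\ast)$ \emph{Near the origin, $\nabla\Phi$ is a homeomorphism from the half-space $\{v_2\geq0\}$ to the wedge $W=\{p_2\geq\kappa|p_1|\}$, where $\kappa=d/4$. It has constant Jacobian, and $\Phi(0)=0$, $\nabla\Phi(0)=0$.}
\medskip

Since $\partial_2\Phi\geq0$ for $v_2\geq0$, the function $\Phi$ is convex on a full neighbourhood of the origin.

\subsection{The local potential}

Put $\ell_0=\frac12\log|w\prod z_j|$, so that $|Z_0/Z_1|=e^{2\ell_0}|x/y|$.

\begin{lem}\label{c0}
On $Y_n\cap\mathcal N(a)$, for $a$ small, $\omega_s=dd^c\Psi_s$ with
\[
\Psi_s=s^2\,\Phi(\xi/s,\,u/s,\,\chi/s)+o(s^2),\qquad \xi=\Big(\log\max(e^{\ell_0}|x|,e^{-\ell_0}|y|)-\tfrac d2\max(u,0)\Big)_+ .
\]
\end{lem}

\begin{proof}
The function $\langle m^0,\log|Z|\rangle$ is pluriharmonic here, because $m^0_0=m^0_1=0$. Up to a constant, take $\Psi_s=s^2\varphi_s-s\langle m^0,\log|Z|\rangle$.

Let $t=\Pi_s(Z)$. Up to $o(1)$, the point $\tau$ is obtained from $t$ by increasing those of $t_0,t_1$ that are maximal. The corresponding entries of $m(t)$ vanish, so $\psi(\tau)\geq\psi(t)-o(1)$. The reverse inequality holds since $\psi$ is decreasing in each variable. By Theorem \ref{known}(3), $\Psi_s=s^2\Phi(v(t))+o(s^2)$.

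It remains to compute $v(t)$. Up to $o(1)$ we have $v_2=u/s$ and $v'=\chi/s$. With $\bar\tau=\frac12(1-\sum_{j\geq2}\tau_j)$ we also have $|v_1|=(\bar\tau-\min(\tau_0,\tau_1))_++o(1)$. The definition of the coordinates gives
\[
\log(e^{\ell_0}|x|)=s(\bar\tau-\tau_0)+\tfrac d2\max(u,0),
\]
and similarly for $e^{-\ell_0}|y|$. Hence $|v_1|=\xi/s+o(1)$. The change of coordinates in Lemma \ref{normal} is negligible in these formulas.
\end{proof}

\section{Flatness of the limit along the discriminant}\label{sec:flat}

\begin{thm}\label{flat}
There are numbers $\sigma\to0$ and block diagonal matrices $T_\sigma=\mathrm{diag}(a_1,a_2,T')\to0$, with $a_1,a_2>0$, such that
\[
\sigma^{-1}\Phi(T_\sigma v)\to\tfrac12|v|^2\ \text{ uniformly on }|v|\leq2,\qquad a_1/a_2\to\infty .
\]
\end{thm}

For the proof we multiply $\Phi$ by a constant, so that $\det D^2\Phi=1$ on $v_2\neq0$. This preserves $(\ast)$. Let $\Phi^*$ be the Legendre transform of $\Phi$.

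\subsection{Monotonicity}

On $v_2>0$ put
\[
p=\nabla\Phi,\qquad H=D^2\Phi,\qquad \rho=\langle v,p\rangle=\Phi(v)+\Phi^*(p),\qquad Q=\langle H^{-1}(Hv-p),Hv-p\rangle .
\]
If a convex function takes values in $[0,\sigma]$ on a convex set and has Hessian determinant $1$ there, then the set has volume at most $C\sigma^{n/2}$. This follows from John's lemma and the interior gradient bound. Hence
\begin{equation}\label{upper}
|\{\Phi<\sigma\}|+|\{\Phi^*\leq\sigma\}\cap W|\leq C\sigma^{n/2}.
\end{equation}

\begin{lem}[\cf \cite{CT}]\label{mono}
For small $\sigma$ we have $|\{\Phi<\sigma\}|\geq C^{-1}\sigma^{n/2}$. Along some sequence $\sigma\to0$, we have $\int_{\{\rho<\sigma/2\}}Q\,dv=o(\sigma^{n/2+1})$.
\end{lem}

\begin{proof}
Let $\gamma(a)=(1-a)_+^2$ and $I(\sigma)=\int_{v_2>0}\gamma(\rho/\sigma)\,dv$. Since $dv=dp$, we can integrate by parts along rays either in the half-space or in the wedge. Both are cones, so there are no boundary terms:
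\[
nI=\sigma^{-1}\int|\gamma'|\,(\rho+\langle Hv,v\rangle),\qquad nI=\sigma^{-1}\int|\gamma'|\,(\rho+\langle H^{-1}p,p\rangle).
\]
Adding these gives $2nI=4\sigma I'+\sigma^{-1}\int|\gamma'|Q$, that is,
\[
\sigma\frac{d}{d\sigma}\big(\sigma^{-n/2}I\big)=-\tfrac14\sigma^{-n/2-1}\int|\gamma'(\rho/\sigma)|\,Q\,dv .
\]
So $\sigma^{-n/2}I$ increases as $\sigma$ decreases. It is bounded by (\ref{upper}), because $\Phi\leq\rho$. Both claims follow.
\end{proof}

\begin{lem}\label{round}
For small $\sigma$ there is $T_\sigma=\mathrm{diag}(a_1,a_2,T')$ of determinant $\sigma^{n/2}$, with $T_\sigma B_{1/C}\subset\{\Phi<\sigma\}\subset T_\sigma B_C$.
\end{lem}

\begin{proof}
We first bound the volume of $\{\Phi^*\leq\sigma\}$. A small $p\in\partial W$ is the gradient at a point with $v_2=0$. Hence $\Phi^*$ is constant on the segment from $p$ to its reflection in $p_2=0$.

Consider a nonempty slice $p'=\mathrm{const}$ of $\{\Phi^*\leq\sigma\}$. It is convex, and symmetric in both axes. If $a$ is the maximum of $p_1$ on it, then it contains the four points $(\pm a,\pm\kappa a)$. Its part in $|p_2|<\kappa|p_1|$ has area $2\kappa a^2$, and its part in $W$ has area at least $\kappa a^2$. So (\ref{upper}) gives $|\{\Phi^*\leq\sigma\}|\leq C\sigma^{n/2}$.

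Let $\Sigma=\{\Phi<\sigma\}$. Its polar body satisfies $\sigma\Sigma^\circ\subset\{\Phi^*\leq\sigma\}$, so $|\Sigma||\Sigma^\circ|\leq C$. Normalise $\Sigma$ linearly to have inner and outer radii comparable to $1$. Then $|\Sigma^\circ|\geq C^{-1}/\mathrm{dist}(0,\partial\Sigma)$, and therefore $\Sigma\subset C(\Sigma\cap-\Sigma)$.

The John ellipsoid of $\Sigma\cap-\Sigma$ is invariant under the reflections in $v_1$ and $v_2$. Its volume is comparable to $\sigma^{n/2}$, by (\ref{upper}) and Lemma \ref{mono}. It defines $T_\sigma$.
\end{proof}

\subsection{Homogeneous solutions}

\begin{lem}\label{liouville}
Let $\phi$ be convex on $\R^n$, homogeneous of degree two, positive away from $0$, and even in $v_2$. Suppose that its MA measure is the Lebesgue measure on $v_2\neq0$. Then $\partial_2\phi(v_1,0+,v')=0$ for almost every $(v_1,v')$.
\end{lem}

\begin{proof}
Second derivatives are taken in the almost everywhere sense of Aleksandrov. The map $\nabla\phi^*$ pushes the Lebesgue measure on $\{\partial_2\phi^*>0\}$ to that on $\{v_2>0\}$. At corresponding points $\phi^*=\phi$, by homogeneity, and almost everywhere the two Hessians are inverse to each other (\cf \cite{McCann}). Integrating by parts in $p_2$ and discarding the nonnegative singular terms, we get
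\begin{equation}\label{bl1}
\int_{v_2>0}v_2^2e^{-\phi}=\int_{\partial_2\phi^*>0}(\partial_2\phi^*)^2e^{-\phi^*}\geq\int_{\partial_2\phi^*>0}\phi^*_{22}\,e^{-\phi^*}\geq\int_{v_2>0}\frac{e^{-\phi}}{\phi_{22}} .
\end{equation}
The last step uses $(H^{-1})_{22}\geq1/H_{22}$ for a positive matrix $H$.

Now let $g(a)=\phi(v_1,a,v')$ for $a>0$, and put $J=\int_0^\infty a^2e^{-g}$. The function $k(a)=e^{g(a)}\int_a^\infty be^{-g(b)}db$ is positive and bounded. It satisfies $g'k-k'=a$ and $\int_0^\infty ke^{-g}=J$. Integration by parts gives
\[
J=\int_0^\infty(g'k-k')^2e^{-g}=\int_0^\infty k'^2e^{-g}+\int_{(0,\infty)}k^2e^{-g}dg'+g'(0+)k(0)^2e^{-g(0)} .
\]
By Cauchy-Schwarz, $J^2\leq\int k^2g''e^{-g}\cdot\int e^{-g}/g''$. Hence $J\leq\int_0^\infty e^{-g}/g''$, with strict inequality if $g'(0+)>0$. Integrating over $(v_1,v')$ and comparing with (\ref{bl1}) proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
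Take the sequence from Lemma \ref{mono}, and let $\Phi_\sigma=\sigma^{-1}\Phi\circ T_\sigma$. By strict convexity, $T_\sigma\to0$. The function $\Phi_\sigma$ satisfies $(\ast)$ with $\kappa$ replaced by $\kappa_\sigma=\kappa a_2/a_1$. By Lemma \ref{round}, a subsequence converges uniformly to a convex function $\phi$ on a small ball $B$, on which $\rho<1/2$ for every $\Phi_\sigma$.

Let $\mathcal E=v\cdot\nabla$. For $\Phi_\sigma$ we have
\[
\mathcal E(\mathcal E-2)\Phi_\sigma=\langle Hv,v\rangle-\rho,\qquad(\langle Hv,v\rangle-\rho)^2\leq Q\,\langle Hv,v\rangle .
\]
The first identity holds on $B$ in the sense of distributions, since $\mathcal E$ is tangent to $v_2=0$. The integral $\int_B\langle Hv,v\rangle$ is bounded by convexity, and $\int_BQ\to0$ by Lemma \ref{mono}. Thus $\mathcal E(\mathcal E-2)\phi=0$. As $\phi(0)=0$, the function $\phi$ is homogeneous of degree two, and we extend it to $\R^n$.

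Its MA measure is the Lebesgue measure on $v_2\neq0$. By (\ref{upper}) the set $\{\phi<1\}$ has finite volume, so it is bounded. Hence Lemma \ref{liouville} applies.

Suppose that $\kappa_\sigma\geq\kappa'>0$ along a subsequence. Then $\phi$ is nondecreasing in the directions $(\pm\kappa',1,0)$ on $v_2\geq0$. This gives $\partial_2\phi(v_1,0+,v')\geq\kappa'|\partial_1\phi(v_1,0,v')|$. The right side is positive on a set of positive measure, contradicting Lemma \ref{liouville}. So $\kappa_\sigma\to0$, that is, $a_1/a_2\to\infty$.

The subgradients of $\Phi_\sigma$ along $B\cap\{v_2=0\}$ lie in a bounded part of $\{|p_2|\leq\kappa_\sigma|p_1|\}$, whose volume tends to $0$. Therefore $\det D^2\phi=1$ on $\R^n$ in the Aleksandrov sense. By the theorem of J\"orgens, Calabi and Pogorelov for weak solutions \cite{CL}, $\phi$ is a quadratic form. It is even in $v_1$ and $v_2$. It remains to multiply $\sigma$ by a small constant and $T_\sigma$ by a fixed block diagonal matrix.
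\end{proof}

\section{The Ooguri-Vafa models}\label{sec:model}

In this section and the next, constants depend only on $n$ and $P$ unless we say otherwise.

\subsection{The Ooguri-Vafa metric}

Write $\eta=\log w=u+\sqrt{-1}\theta$. Let $G(\mu,\eta)$ be the harmonic function on $\R\times\C/2\pi\sqrt{-1}\Z$ with the pole $\frac12|(\mu,\eta)|^{-1}$ at the origin and with $G=-\frac1{2\pi}\log r+O(e^{-r})$ at infinity. Put
\[
V=A+\sum_{i=1}^dG(\mu,\eta-\eta_i),\qquad V_R=A-\frac d{2\pi}\log R .
\]
For $R\geq1$ we have $V\geq V_R-C$ on $\{r<4R\}$.

If $V_R$ is large, the Gibbons-Hawking metric $V(d\mu^2+|d\eta|^2)+V^{-1}\vartheta^2$, where $\vartheta$ is the connection form, is smooth and Ricci-flat over $\{r<4R\}$. This is the Ooguri-Vafa metric \cite{OV,GW}. We use the complex structure in which $\mu$ is the moment map. It identifies the total space with an open subset of $Y$ (\cf \cite{LeBrun,Li3}), through
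\begin{equation}\label{xmu}
\tfrac12\log|x/y|=\int_0^\mu V\,d\mu' .
\end{equation}
A K\"ahler potential is
\[
K_A=\int_0^\mu\mu'V\,d\mu'+\tfrac12Au^2+K_0(\eta),\qquad\text{where }\ \Delta K_0=\sum_iG(0,\eta-\eta_i).
\]
Here $K_0$ is a fixed periodic solution with $K_0=-\frac d{4\pi}u^2\log(2+|u|)+O(1+u^2)$.

Indeed $K_A$ is the Legendre transform, in the variable $\mu$, of the harmonic function $\int_0^\mu\!\int_0^{\mu'}V-\frac12Au^2-K_0$. It follows that $dd^cK_A$ has the same volume form as the Euclidean metric in the coordinates $\log x,\eta$. It also follows that, regarding $K_A$ as a function of $\xi_0=\frac12\log|x/y|$, $\eta$ and $A$,
\begin{equation}\label{deriv}
\partial_{\xi_0}K_A=\mu,\qquad\partial_AK_A=\tfrac12(u^2-\mu^2).
\end{equation}

Away from the centres, $V-V_R=O(1+|\log(r/R)|)$. Integrating, we find on $\{r<4R\}$ that
\begin{align}
K_A&=\tfrac12V_R(\mu^2+u^2)+O(R^2),\label{asymK}\\
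\log|x|&=V_R\mu+O(R)\qquad\text{if }\mu\geq1\text{ or }|u|\geq C.\label{asymx}
\end{align}
For (\ref{asymx}) we use $\log|x|=\xi_0+\frac12\log|P|$, in which the logarithmic singularities at $\eta=\eta_i$ cancel when $\mu>0$. The same formula holds for $\log|y|$, with $-\mu$ in place of $\mu$. Since $\max(|x|,|y|)$ increases with $|\mu|$, on the whole region
\begin{equation}\label{asymmax}
\log^+\max(|x|,|y|)=V_R|\mu|+O(R+V_R).
\end{equation}

\subsection{The family of models}

\begin{Def}
A \emph{model} is a collection $M=(c,A,\ell,b,e)$. Here $c>0$, $A\in\R$, the functions $\ell,e$ are real affine functions of $(u,\chi)$, and $b$ is an affine map from $(u,\chi)$ to $\R^{n-2}$ whose linear part $B$ in $\chi$ is invertible. Its potential on $Y_n$ is
\[
K_M=c\,K_A(e^\ell x,e^{-\ell}y,w)+\tfrac12|b|^2+e .
\]
Its \emph{centre} is the value of $\chi$ at which $b(0,\chi)=0$. Its \emph{shear} consists of the linear part of $\ell$ and of $\partial_ub$.
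\end{Def}

The function $K_A$ is invariant under the circle action on $(x,y)$. So we may locally replace $\ell$ by a holomorphic function $\ell^\C$ with real part $\ell$, and likewise for $b$. This shows that $dd^cK_M$ is locally a product. Its volume form is $c^2(\det B)^2$ times the Euclidean one defined by $\Omega$. From now on $\mu$ denotes the moment map evaluated at $(e^\ell x,e^{-\ell}y,w)$.

At the scale $R$ we put
\[
h=h_M(R)=cV_RR^2,\qquad\pi=\pi_{M,R}=(\pi_1,\pi_2,\pi')=\Big(\frac\mu R,\frac uR,\frac b{\sqrt h}\Big),
\]
and $D_M(R)=\{|\pi|<1\}$. The map $\pi$ is proper. For two models with the same centre, define
\[
d_R(M,\tilde M)=\Big|\log\frac{\tilde c}c\Big|+\frac{|\tilde A-A|}{V_R}+\frac{\|\tilde\ell-\ell\|}{V_RR}+\frac{\|\tilde b-b\|}{\sqrt h}+\frac{\|\tilde e-e\|}h ,
\]
where $\norm\cdot$ is the supremum over $|(\pi_2,\pi')|\leq1$. Inspecting each term gives
\begin{equation}\label{scales}
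d_R(M,\tilde M)\leq C\frac{V_{R'}}{V_R}\,d_{R'}(M,\tilde M)\qquad\text{for }R'\leq R .
\end{equation}

Every polynomial of degree at most two on $\R^n$ can be written uniquely as
\[
q=\tfrac\gamma2(\pi_1^2+\pi_2^2)+\tfrac{\gamma'}2(\pi_2^2-\pi_1^2)+\pi_1l(\pi_2,\pi')+\langle\pi',\Gamma\pi'+\pi_2\nu\rangle+l'(\pi_2,\pi'),
\]
with $l,l'$ affine, $\Gamma$ a symmetric matrix and $\nu\in\R^{n-2}$. Let $|q|$ be the norm of its coefficients. Define
\[
M^q=\big(\exp(\gamma)c,\ \ A+\gamma'V_R,\ \ \ell+V_RR\,l,\ \ \exp(\Gamma)(b+\sqrt h\,\pi_2\nu),\ \ e+hl'\big).
\]

\begin{lem}\label{variation}
Suppose that $R$ and $V_R$ are large. Then on $\{|\pi|<2\}$ the following hold.
\begin{enumerate}
\item $|K_M-e-\frac12h|\pi|^2|\leq Ch/V_R$.
\item If $d_R=d_R(M,\tilde M)$ is small, then $|\pi_{\tilde M,R}-\pi|\leq Cd_R$ and $|K_{\tilde M}-K_M|\leq Cd_Rh$.
\item If $|q|$ is small, then $d_R(M,M^q)\leq C|q|$ and
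\[
|K_{M^q}-K_M-h\,q(\pi)|\leq C|q|(|q|+V_R^{-1})h,\qquad(dd^cK_{M^q})^n=e^{\Delta q}(dd^cK_M)^n .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is (\ref{asymK}). Now vary the parameters along a path, keeping the point of $Y_n$ fixed. By continuity we may assume $xy\neq0$. Then (\ref{xmu}) and (\ref{deriv}) give
\[
\dot\mu=\frac{\dot\ell-\dot A\mu}V,\qquad\dot K_M=\dot c\,K_A+\tfrac12c\dot A(u^2-\mu^2)+c\mu\dot\ell+\langle b,\dot b\rangle+\dot e .
\]
Since $V\geq V_R/2$, integration along the straight path from $M$ to $\tilde M$ gives (2).

Along the path $M^{\lambda q}$, $0\leq\lambda\leq1$, the same formulas and (\ref{asymK}) give $\dot K_M=h\,q(\pi)+O(|q|^2+|q|/V_R)h$. Finally $c^2(\det B)^2$ is multiplied by $\exp(2\gamma+2\,\mathrm{tr}\,\Gamma)=e^{\Delta q}$.
\end{proof}

\subsection{Charts away from the axis}

Let $\mathcal Z=\{\pi_1=\pi_2=0\}\subset\R^n$. Fix $a>0$, and a point of the unit ball at distance at least $a$ from $\mathcal Z$. Over the ball of radius $a/4$ around this point, either $|u|\geq aR/4$ throughout, or $\mu$ has a fixed sign and $|\mu|\geq aR/4$ throughout. On the universal cover of this region put
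\[
\zeta=\Big(\frac{\log x+\ell^\C}{V_RR},\ \frac\eta R,\ \frac{b^\C}{\sqrt h}\Big).
\]
In the case $\mu\leq-aR/4$, use $-\log y$ in place of $\log x$.

\begin{lem}\label{charts}
If $R$ and $V_R$ are large in terms of $a$, then $\zeta$ is a holomorphic chart whose image contains the tube domain over the concentric ball of radius $a/8$. We have $\mathrm{Re}\,\zeta=\pi+O(V_R^{-1})$. On a slightly smaller tube,
\[
h^{-1}(K_M-e)=\tfrac12|\mathrm{Re}\,\zeta|^2+O(V_R^{-1})\quad\text{in every }C^k .
\]
The deck group is a lattice of imaginary translations, with covering radius at most $C(R^{-1}+|B|h^{-1/2})$.
\end{lem}

\begin{proof}
The estimate for $\mathrm{Re}\,\zeta$ is (\ref{asymx}). The statement on the image follows, because $|x|$ increases continuously with $\mu$. A computation of the Jacobian shows that $h^{-1}dd^cK_M$ has the Euclidean volume form in the chart $\zeta$. So Lemma \ref{variation}(1) and Theorem \ref{savin} give the $C^k$ estimate.

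In the order $\zeta_1,\zeta',\zeta_2$, the period matrix is block triangular. Its diagonal blocks are $2\pi$ times $(V_RR)^{-1}$, $Bh^{-1/2}$ and $R^{-1}$. This bounds the covering radius.
\end{proof}

\section{Estimates on the K\"ahler potential}\label{sec:decay}

Fix $0<\alpha<1$. We consider smooth psh functions $\varphi$ on $D_M(R)$ satisfying
\begin{equation}\label{eq}
(dd^c\varphi)^n=e^f(dd^cK_M)^n,\qquad f\text{ pluriharmonic}.
\end{equation}

\subsection{Improvement at one scale}

\begin{prop}\label{step}
There are constants $\lambda\in(0,\frac14)$, $\epsilon_0$, $\Lambda$ and $C_0$, depending on $n,P,\alpha$, with the following property. Suppose that $R\geq\Lambda$, $V_R\geq\Lambda$, $h\geq\Lambda|B|^2$ and $0<\epsilon\leq\epsilon_0$. Let $\varphi$ satisfy (\ref{eq}), with
\[
|f|\leq\epsilon^2,\qquad|\varphi-K_M|\leq\epsilon h\quad\text{on }D_M(R).
\]
Then there is a harmonic polynomial $q$ of degree at most two, with $|q|\leq C_0$, such that $\tilde M=M^{\epsilon q}$ satisfies $D_{\tilde M}(\lambda R)\subset D_M(R)$ and
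\[
|\varphi-K_{\tilde M}|\leq\lambda^\alpha\epsilon\,h_{\tilde M}(\lambda R)\quad\text{on }D_{\tilde M}(\lambda R).
\]
\end{prop}

\begin{proof}
Choose $C_0$ so that every harmonic function $g$ on the unit ball with $|g|\leq1$ has second Taylor polynomial $q$ satisfying $|q|\leq C_0$, and $|g-q|\leq C_0|\pi|^3$ on $B_{1/2}$. Choose $\lambda<\frac14$ with $2C_0\lambda\leq\lambda^\alpha$. Suppose that the statement fails for a sequence with $\Lambda\to\infty$ and $\epsilon\to0$. Put $g_j=(\varphi-K_M)/(\epsilon h)$ for the $j$-th term, so that $|g_j|\leq1$.

\emph{Step 1: convergence away from the axis.} In the charts of Lemma \ref{charts}, Theorem \ref{savin} bounds $g_j$ in every $C^k$. The metrics $h^{-1}dd^cK_M$ converge to the Euclidean metric, and $|f|/\epsilon\to0$. So (\ref{eq}) shows that every subsequential limit of $g_j$ is harmonic. The covering radius of the deck group tends to $0$, so the limit depends only on $\mathrm{Re}\,\zeta$.

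After passing to a subsequence, there is thus a harmonic function $g$ on $B_1\setminus\mathcal Z$ such that $g_j-g\circ\pi\to0$ uniformly over compact subsets. It is bounded and $\mathcal Z$ has codimension two, so $g$ extends harmonically to $B_1$.

\emph{Step 2: convergence across the axis.} We claim that $g_j-g\circ\pi\to0$ uniformly over $\overline{B}_{1/2}$. Let $o=(0,0,o')\in\mathcal Z\cap\overline B_{1/2}$ and $a>0$. Choose $\rho\in(0,\frac14)$ with $|g-g(o)|<a$ on $B_{2\rho}(o)$. Then choose $\rho'<\rho$ with $4n\rho'^2<a\rho^2$. Consider the thin tube and the polynomial
\[
\mathcal T=\{|(\pi_1,\pi_2)|<\rho',\ |\pi'-o'|<\rho\},
\]
\[
Q=2a+\frac4{\rho^2}\Big(|\pi'-o'|^2+n(\rho'^2-\pi_1^2-\pi_2^2)\Big).
\]
We have $\Delta Q<0$. On the side of $\mathcal T$ we have $Q\geq2a$, and on its ends we have $Q\geq4$.

Let $K^\pm$ be the potentials of the models $M^{\epsilon(g(o)\pm Q)}$. By Lemma \ref{variation}(3),
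\[
K^\pm=K_M+\epsilon h\,\big(g(o)\pm Q(\pi)+o(1)\big).
\]
For large $j$ we therefore have $K^-<\varphi<K^+$ on the boundary of $\pi^{-1}(\mathcal T)$. On the side this follows from Step 1, and on the ends from $|g_j|\leq1$. Moreover $|f|\leq\epsilon^2\ll\epsilon|\Delta Q|$, so
\[
(dd^cK^+)^n<(dd^c\varphi)^n<(dd^cK^-)^n .
\]
All three functions are smooth and psh on $\pi^{-1}(\mathcal T)$, including the Gibbons-Hawking centres, and this set is relatively compact. Hence $\varphi-K^+$ has no interior maximum and $\varphi-K^-$ has no interior minimum.

We conclude that $|g_j-g(o)|\leq Q(\pi)+o(1)$ over $\mathcal T$. Since $Q(o)<3a$, we get $|g_j-g\circ\pi|\leq5a$ over a fixed neighbourhood of $o$, for large $j$. The claim follows by compactness.

\emph{Step 3: changing the model.} Let $q$ be the second Taylor polynomial of $g$ at $0$, and let $\tilde M=M^{\epsilon q}$. Since $V_R\to\infty$ we have $V_{\lambda R}/V_R\to1$. By Lemma \ref{variation}(2),
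\[
h_{\tilde M}(\lambda R)=(\lambda^2+o(1))h,\qquad D_{\tilde M}(\lambda R)\subset\{|\pi|\leq\lambda+o(1)\}.
\]
On this set, Step 2 and Lemma \ref{variation}(3) give
\[
|\varphi-K_{\tilde M}|\leq\epsilon h(C_0\lambda^3+o(1))\leq\lambda^\alpha\epsilon\,h_{\tilde M}(\lambda R)
\]
for large $j$. This is a contradiction.
\end{proof}

\subsection{The $\epsilon$-regularity theorem}

\begin{thm}\label{epsreg}
There are $\epsilon_1,\Lambda_1,C$, depending on $n,P,\alpha$, with the following property. Let $M$ be a model and $R_0\geq2R_*$, with
\[
R_*\geq\Lambda_1,\qquad V_{R_0}\geq\Lambda_1,\qquad cR_*^2\geq|B|^2 .
\]
Let $0<\epsilon\leq\epsilon_1$. Let $\varphi$ satisfy (\ref{eq}) on $D_M(R_0)$, with
\[
|f|\leq\epsilon^2(R_*/R_0)^{2\alpha},\qquad|\varphi-K_M|\leq\epsilon\,h_M(R_0).
\]
Then there is a model $\tilde M$, with the same centre and volume form as $M$, such that $d_{R_0}(M,\tilde M)\leq C\epsilon$ and
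\[
|\varphi-K_{\tilde M}|\leq C\epsilon\Big(\frac R{R_0}\Big)^\alpha h_{\tilde M}(R)\quad\text{on }D_{\tilde M}(R),\qquad\text{for all }R_*\leq R\leq R_0/2 .
\]
\end{thm}

\begin{proof}
Put $R_k=\lambda^kR_0$, $\epsilon^{(k)}=\lambda^{k\alpha}\epsilon$ and $M_0=M$. As long as $R_k\geq R_*$, we apply Proposition \ref{step} to $M_k$ at the scale $R_k$, and call the result $M_{k+1}$. The polynomials used are harmonic, so the volume form and $f$ do not change.

Let $V^{(k)}$ be the value of $V_{R_k}$ for $M_k$. Then
\[
V^{(k+1)}=(1+O(\epsilon^{(k)}))V^{(k)}+\frac d{2\pi}\log\frac1\lambda .
\]
The numbers $\epsilon^{(k)}$ have a small sum. Hence $V^{(k)}\geq V^{(0)}/2$, and $c$ and $|B|$ change by a factor close to $1$. So the hypotheses of Proposition \ref{step} persist if $\Lambda_1$ is large. We also have $V^{(l)}\leq C(1+l-k)V^{(k)}$ for $l\geq k$.

Let $\tilde M$ be the last model obtained. By (\ref{scales}) and induction on the number of steps,
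\[
d_{R_k}(M_k,\tilde M)\leq C\sum_{l\geq k}(1+l-k)\,\epsilon^{(l)}\leq C\epsilon^{(k)} .
\]
Given $R$, choose $k$ with $\lambda R_k/2<R\leq R_k/2$. By Lemma \ref{variation}(2) we have $D_{\tilde M}(R)\subset D_{M_k}(R_k)$, and on this set $|K_{\tilde M}-K_{M_k}|\leq C\epsilon^{(k)}h_{M_k}(R_k)$. Since $|\varphi-K_{M_k}|\leq\epsilon^{(k)}h_{M_k}(R_k)$ there, the theorem follows.
\end{proof}

\section{Metric asymptote and SYZ fibration}\label{sec:final}

\subsection{Proof of Theorem \ref{main}}

By compactness it suffices to treat all $t\in\Sing^\circ$ near a given point $t^0$. Fix $\alpha<\alpha'<1$. We will apply Theorem \ref{epsreg} with the exponent $\alpha'$ and a small $\epsilon$.

\emph{The initial model.} Take $\sigma$ and $T_\sigma=\mathrm{diag}(a_1,a_2,T')$ far along the sequence of Theorem \ref{flat}, and keep them fixed as $s\to\infty$. Define $R_0$ and a model $M$ by
\[
R_0=a_2s,\qquad V_{R_0}=\frac{a_1}{a_2},\qquad c=\frac\sigma{a_1a_2},\qquad\ell=\ell_0,\qquad b=\sqrt\sigma\,T'^{-1}\chi,\qquad e=0 .
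\]
Then $h=\sigma s^2$, and $V_{R_0}$ is as large as we like. By (\ref{asymmax}), the set $D_M(R_0)$ lies in the region of Lemma \ref{c0}, and the function $\xi$ of that lemma satisfies $\xi=V_{R_0}|\mu|+O(R_0+V_{R_0})$. Hence
\[
T_\sigma^{-1}(\xi,u,\chi)/s=(|\pi_1|,\pi_2,\pi')+O(V_{R_0}^{-1})+o(1).
\]
Lemma \ref{c0}, Theorem \ref{flat} and Lemma \ref{variation}(1) now show that $|\Psi_s-K_M|/h$ is as small as we like on $D_M(R_0)$, for large $s$.

By Lemma \ref{normal}, $(dd^c\Psi_s)^n$ is a constant multiple of $e^f(dd^cK_M)^n$, with $f$ pluriharmonic and exponentially small. The constant is close to $1$. Indeed, in a chart of Lemma \ref{charts} the functions $\Psi_s/h$ and $K_M/h$ are uniformly close, and the MA operator is continuous under uniform convergence. We multiply $c$ by a factor close to $1$ to make the constant equal to $1$.

For $t$ near $t^0$, we move the centre to the corresponding value $\chi_t$ of $\chi$. This changes $b$ and $e$ but not $K_M$. We also replace $R_0$ by $R_0/2$. The hypotheses of Theorem \ref{epsreg} then hold for large $s$, with a large constant $R_*$ independent of $s$.

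Let $\tilde M$ be the resulting model, and put $\omega_{t,s}=dd^cK_{\tilde M}$. The bound $d_{R_0}(M,\tilde M)\leq C\epsilon$ gives $\tilde A=\frac d{2\pi}\log s+O(1)$, together with the stated bounds on $\tilde c$, $\tilde B^{\pm1}$ and the shear. If $\delta$ is small, then (\ref{asymmax}) and Lemma \ref{variation}(2) give $U_{t,s}\subset D_{\tilde M}(R_0/8)$.

\emph{The region $r\geq R_*$.} At a point of $U_{t,s}$ with $r\geq R_*$, take $R=2r$. Then $|(\pi_1,\pi_2)|=\frac12$. Since $|\chi-\chi_t|\leq C$, we have
\[
|\tilde b|\leq C'+C\epsilon\sqrt{cV_{R_0}}\,|u|,
\]
where $C'$ is independent of $s$ and $R_*$. So $|\pi'|\leq\frac14$ if $R_*$ is large.

We apply Theorem \ref{savin} in a chart of Lemma \ref{charts}, using the bound of Theorem \ref{epsreg}. This gives
\begin{equation}\label{outer}
\big\|h^{-1}(\Psi_s-K_{\tilde M})\big\|_{C^k(\zeta)}\leq C_k\epsilon\,(R/R_0)^{\alpha'} .
\end{equation}
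As $h\geq C^{-1}r^2$, the required estimate follows.

\emph{The region $r\leq R_*$.} Here Theorem \ref{epsreg} gives $|\Psi_s-K_{\tilde M}|\leq Cs^{-\alpha'}\log s$ on $D_{\tilde M}(4R_*)$. On this set $V=\tilde A+\sum_i\frac12|(\mu,\eta-\eta_i)|^{-1}+O(1)$, with a smooth bounded remainder near each centre.

Multiply the Ooguri-Vafa metric by $\tilde A$, and the coordinates $\mu,\eta$ by $\tilde A$. As $\tilde A\to\infty$, its pointed limits are the Taub-NUT metric and the flat $\R^3\times S^1$. So the model has holomorphic charts of uniformly bounded geometry at the length scale $\tilde A^{-1/2}$. Theorem \ref{savin} in these charts gives
\[
|\nabla^k(\omega_s-\omega_{t,s})|\leq C_ks^{-\alpha'}(\log s)^{2+k/2}\leq C_ks^{-\alpha}.\tag*{\qed}
\]

\subsection{Proof of Corollary \ref{bubble}}

For $r\geq R_*$ the curvature of $\omega_s$ is bounded, by (\ref{outer}) and Lemma \ref{charts}. For $r\leq R_*$, the curvature of the model is at most $C\tilde A$. At the centres it is at least $C^{-1}\tilde A$, because $(\tilde A/\tilde c)\,\omega_{t,s}$ converges there to Taub-NUT$\times\C^{n-2}$. By Theorem \ref{main} the same statements hold for $\omega_s$.

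By Lemma \ref{normal}, at a point with $Z_0=Z_1=0$ the functions $x$, $y$ and $P(w)$ are $O(e^{-\delta_0s/2})$. Since $T_\sigma$ is small, we have $|\tilde\ell|\leq\delta_0s/4$ there. So such a point is exponentially close to a centre.\qed

\subsection{Proof of Theorem \ref{slag}}

We apply Lemma \ref{perturb} in two overlapping regions, with $L=s^{C\beta}$ and $\beta$ small. The form $\omega_s$ is exact in both. We rescale $\Omega_s$ by a constant, to match the volume form.

\emph{The region $r\leq2\sqrt s$.} The level sets of $(\mu,u,\chi)$ are special Lagrangian for the model. Indeed $\omega_{t,s}$ vanishes on them, and $\Omega$ restricts to a constant multiple of $d\arg x\wedge d\theta\wedge\bigwedge d\arg z_j$. They are smooth tori unless $(\mu,u)=(0,\mathrm{Re}\,\eta_i)$ for some $i$.

Consider a ball of radius $s^{-\beta}/4$ in $(\mu,u,\chi)$, whose centre is at distance at least $s^{-\beta}$ from these singular values. Over this ball one of $x,y$ is nowhere zero. Its argument, together with $\theta$ and $\arg z$, trivialises the fibration. By the formula for $V$ and (\ref{xmu}), the coefficients of the model are bounded in $C^5$ by $s^{C\beta}$, after rescaling to the unit ball. The actual structure differs from the model by $O(s^{C\beta-\alpha/2})$, by Theorem \ref{main}. So Lemma \ref{perturb} applies if $\beta$ is small.

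\emph{The region $r\geq\sqrt s$.} We use the logarithmic coordinates of Lemma \ref{charts}, without rescaling, over a unit ball in their real parts. By (\ref{outer}), the coefficient matrix of $\omega_s$ and its inverse are bounded by a power of $\log s$. Its derivatives of order $1$ to $5$ are $O(r^{-1}(\log s)^C)$.

Since $\omega_s$ is exact, the imaginary part of this matrix has mean zero on each torus. So $\omega_s$ is within $s^{-1/2}(\log s)^C$ of a flat form with real constant coefficients. The logarithmic tori are special Lagrangian for that form, and Lemma \ref{perturb} applies again.

\emph{Compatibility.} On overlaps, each torus of one local reference fibration is a graph over a torus of the other, of size bounded by a negative power of $s$ independent of $\beta$, up to a factor $s^{C\beta}$. There are three cases.
\begin{itemize}
\item The tori defined by $\log|x|$ and by $\log|y|$ differ by $O(e^{-|u|})$, as $xy=P(w)$.
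\item For $r\geq\sqrt s$, the tori of the model differ from the logarithmic tori by an exponentially small amount, since $V$ is independent of $\theta$ up to $O(e^{-r})$.
\item The models of two overlapping slices are both close to $\omega_s$, and are invariant under the same circle action. So the differentials of their moment maps are close.
\end{itemize}
The uniqueness statement in Lemma \ref{perturb} therefore shows that the local fibrations agree on overlaps. It also shows that they agree with the fibration of the generic region \cite{LiFermat,HJMM}, whose fibres are small perturbations of the logarithmic tori.\qed

\end{document}
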